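\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The maximal current through a driven disordered wire]
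{On fluctuations and the maximal current through a driven disordered wire}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model on a strip under an arbitrary time-dependent drive.
For potentials with bounded density and a finite fractional moment, however weak,
we show that the mean current through a wire of length $L$ is at most $C/\log L$.
The charge carried along an infinite wire in time $t$ is therefore at most
$Ct/\log t$. The drive need not be periodic, smooth or small. For drives of period
$T$ we bound the localization length by $\exp(CT)$. For bounded potentials all
three estimates are attained, up to the constants, by explicit drives.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the equation $i\partial_t\psi=H(t)\psi$ on
$l^2(\Z,\CC^W)$, where
\begin{equation*}
(H(t)\psi)_n=B_{n-1}(t)^*\psi_{n-1}+B_n(t)\psi_{n+1}+(S_n(t)+V_n)\psi_n
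\end{equation*}
and $V_n=\diag(V_{(n,1)},\dots,V_{(n,W)})$. We call $\{n\}\times\{1,\dots,W\}$ the
$n$-th slice. The family $(B_n,S_n)$ is the \emph{drive}. It is not random, the
$B_n$ are measurable with $\norm{B_n(t)}\le1$, and the $S_n$ are Hermitian and
locally integrable. The bound on $B_n$ only fixes the unit of time, and $S_n$ may
be as large as one likes. The potentials $V_i$ are independent real random
variables, constant in time, with densities $\rho_i$ such that
\begin{equation}\label{eq:hyp}
\sup_x\rho_i(x)\le A_0,\qquad \E|V_i|^a\le A_1,
\end{equation}
for some $a\in(0,1]$.

We ask how much transport a drive can restore in such a wire. Soffer and Wang
\cite{SW} and Bourgain and Wang \cite{BW} proved that at large disorder
localization survives periodic and quasi-periodic perturbations which decay in
space. Ducatez and Huveneers \cite{DH} treated periodic driving of all sites, at
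large disorder and above a threshold frequency. Markovian noise, on the other
hand, produces diffusion \cite{Sch15}. Bounds valid for all drives are known when
the hopping itself has arbitrarily weak links \cite{BEGG}. For random potentials
and a general drive we know of no published bound better than the ballistic one.

The question is most concrete for the Thouless pump \cite{Th}, a slow periodic
drive which moves one particle per cycle. Wauters et al.\ \cite{WRCSP} reported
numerically that at weak disorder it has extended Floquet states and carries a
steady current. Grabarits et al.\ \cite{GTFA} and Vuina et al.\ \cite{VLCC} found
instead that it breaks down at every finite period, according to \cite{VLCC} on a
time scale exponential in the period. None of these works is rigorous. We
determine the order of the largest current that any drive can sustain, and of the
logarithm of the largest localization length that a drive of given period can
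produce. The method comes from the fluctuation argument of Binder, Goldstein and
Voda \cite{BGV} for the static strip, which in turn builds on Schenker's
\cite{Sch09}.

Here is the notation for the statements. Let $U(t,t')$ be the propagator. It is
defined by passing to the interaction picture for $\bigoplus_n(S_n+V_n)$ and
summing the Dyson series. Its $W\times W$ blocks are $U(t,t')(y,x)$, $x,y\in\Z$.
We write $\norm{\cdot}_2$ for the Hilbert--Schmidt norm and set
\begin{equation*}
\cN_L(t)=\sum_{x\le0}\sum_{y\ge L}\norm{U(t,0)(y,x)}_2^2 .
\end{equation*}
If the slices $x\le0$ are initially filled with free fermions and the others are
empty, this is the number of particles in the slices $y\ge L$ at time $t$. Without
disorder it can grow linearly in $t$. Unless stated otherwise, $C$ and $c$ denote
positive constants depending only on $A_0,A_1,a,W$. They never depend on the drive.

The main result is proved in Section~\ref{sec:prop}.

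\begin{theorem}\label{thm:current}
The following hold for every drive.
\begin{enumerate}[(i)]
\item For $L\ge2$ and $t\ge1$,
\begin{equation*}
\E\,\cN_L(t)\le\frac{Ct}{\log L}.
\end{equation*}
Only the potentials in the slices $1,\dots,L$ need to be random here. The others
may be any fixed real numbers.
\item For $t\ge2$ we have $\E\,\cN_1(t)\le Ct/\log t$.
\item If the $V_i$ are identically distributed and the drive is $q$-periodic in
$n$, then for $t\ge2$
\begin{equation*}
\E\sum_y|y|\,\norm{U(t,0)(y,0)}_2^2\le\frac{Cqt}{\log t}.
\end{equation*}
\end{enumerate}
\end{theorem}

Thus no drive sustains a current in an infinite disordered wire. This covers
quasi-periodic drives with any number of frequencies, as studied numerically in
\cite{HDBF}. After a gauge transformation, (iii) covers a uniform electric field
with any time dependence.

For periodic drives the same mechanism controls the localization length. The
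point of the next theorem, proved in Section~\ref{sec:periodic}, is the dependence
on the period. A period below $1$ can be replaced by a multiple in $[1,2)$.

\begin{theorem}\label{thm:periodic}
If the drive has period $T\ge1$ in time, then for all $x,y\in\Z$
\begin{equation*}
\E\sup_{t,t'}\norm{U(t,t')(x,y)}\le2\exp\left(-e^{-CT}|x-y|\right).
\end{equation*}
In particular $\E\sup_t\cN_1(t)\le e^{CT}$, with a larger $C$.
\end{theorem}

In Section~\ref{sec:examples} we show that these rates cannot be improved for any
bounded law.

\begin{theorem}\label{thm:sharp}
Let $W=1$ and $b>0$. There are $c=c(b)>0$ and drives, chosen independently of the
potentials, with the following properties whenever $\sup_n|V_n|\le b$.
\begin{enumerate}[(i)]
\item For each $L\ge2$, some drive gives
$\liminf_{t\to\infty}\cN_L(t)/t\ge c/\log L$, provided $V_n=0$ for $n\notin[1,L]$.
\item Some drive, $2$-periodic in $n$, makes both $\cN_1(t)$ and
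$\sum_y|y||U(t,0)(y,0)|^2$ at least $ct/\log t$ for all large $t$.
\item For each large $T$, some $T$-periodic drive gives
$|U(kT/2,0)(k,0)|\ge1/2$ for all integers $0\le k\le e^{cT}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The drive must not know the potentials, since $S_n=-V_n$ removes them. Some
regularity of the law is needed as well: for Bernoulli potentials there is a
periodic drive with exactly ballistic transport (Section~\ref{sec:examples}). We
do not decide whether quasi-periodic drives preserve localization. For drives
with no spatial periodicity, Theorem~\ref{thm:current} bounds the charge, not the
speed of a single wave packet.
\end{remark}

We now explain the argument. In \cite{BGV} the Green's function across a slice is
a ratio of polynomials in the potentials of that slice, and the numerator has the
lower degree. The ratio vanishes at infinity, so its logarithm must fluctuate, and
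a Bessel inequality adds up the fluctuations due to different slices.

For a general drive there is no conserved energy and there are no polynomials.
Nor can one wait for a large potential, as in \cite{BGV} and \cite{SS}, because
the potentials may be bounded. We send the potentials of a slice to $-i\infty$
instead. The evolution then stays contractive, and in the limit the slice is a
reflecting wall. We compare the true evolution with the reflected one through a
Herglotz function of these potentials. It vanishes at infinity, which replaces the
difference of degrees, and its imaginary part dominates the transmitted charge.
If much charge is transmitted, this function has a large mean and must fluctuate.
Bessel's inequality does not leave room for this to happen in every slice.

The first of these two steps is isolated in the following theorem, proved in
Section~\ref{sec:fluct}. Let $\one=(1,\dots,1)\in\R^d$. We say that a measurable
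function $\phi:\R^d\to\CC$ is in the class $\cP(m)$ if for almost every $v\in\R^d$
there is a function $F$, analytic in the upper half-plane, such that
\begin{equation}\label{eq:class}
\Im F\ge0,\qquad|F(z)|\le\frac m{\Im z},\qquad
F(x+i0)=\phi(v-x\one)\ \text{ for a.e. }x\in\R .
\end{equation}

\begin{theorem}\label{thm:fluct}
Let $V\in\R^d$ have independent components satisfying \eqref{eq:hyp}. There is
$C_0=C_0(A_0,A_1,a,d)$ such that for all $\phi\in\cP(m)$, $\gamma\in\CC$ and
$M\ge1$,
\begin{equation*}
|\gamma|\le\frac{2m}M+e^{C_0M}\,\E|\phi(V)-\gamma| .
\end{equation*}
\end{theorem}

\section{Lower bound for the fluctuations of a Herglotz function of several
variables}\label{sec:fluct}

We prove Theorem~\ref{thm:fluct} by restricting $\phi$ to a suitable line and
using the subharmonicity of $\log|F-\gamma|$. The one-variable facts are recalled
in Appendix~\ref{app:herglotz}. We then record some consequences of
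\eqref{eq:class} for later use.

\begin{proof}[Proof of Theorem~\ref{thm:fluct}]
Put $\sigma=\E|\phi(V)-\gamma|$. We may assume $\sigma<\infty$ and
$|\gamma|>2m/M$. Choose $b=b(A_1,a,d)\ge1$ with $\PP(V\in[-b,b]^d)\ge3/4$. By
Markov's inequality the set
\begin{equation*}
\Omega=\{v\in[-b,b]^d:|\phi(v)-\gamma|\le2\sigma\}
\end{equation*}
has probability at least $1/4$, and so Lebesgue measure at least $A_0^{-d}/4$.
Write $v=(v',0)-x\one$. This change of variables preserves measure, and on
$\Omega$ we have $|x|\le b$ and $v'\in[-2b,2b]^{d-1}$. By Fubini's theorem there
are a function $F$ as in \eqref{eq:class} and a set $I\subset[-b,b]$ such that
\begin{equation*}
|I|\ge c_0:=\tfrac14A_0^{-d}(4b)^{1-d},\qquad
|F(x+i0)-\gamma|\le2\sigma\quad(x\in I).
\end{equation*}

Let $\omega$ be the harmonic measure at $iM$. Then
\begin{equation*}
\theta:=\omega(I)\ge\frac{c_0M}{\pi(b^2+M^2)}\ge\frac{c_0}{2\pi b^2M}.
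\end{equation*}
Set $u=F/\gamma-1$. Since $|F(iM)|\le m/M<|\gamma|/2$, we have $|u(iM)|\ge1/2$. On
$I$ we have $|u|\le2\sigma/|\gamma|$. Off $I$ we use
$\log|u|\le2|u|^{1/2}\le2+2|F/\gamma|^{1/2}$. By \eqref{eq:kolm}, the integral of
the last expression against $\omega$ is at most $4$. Now \eqref{eq:jensen} gives
\begin{equation*}
-\log2\le\theta\log(2\sigma/|\gamma|)+4 .
\end{equation*}
Hence $\sigma>0$ and $|\gamma|\le2e^{5/\theta}\sigma\le e^{C_0M}\sigma$.
\end{proof}

\begin{lemma}\label{lem:class}
Let $s=a/8$.
\begin{enumerate}[(i)]
\item Suppose that $\phi(\cdot,\eta)$ is a jointly measurable family in $\cP(m)$
and that the corresponding functions $F$ have a common bound. Then its average
against a probability measure in $\eta$ is in $\cP(m)$.
\item If $\phi\in\cP(m)$, then $\int_Q|\phi|^{1/2}\le C_dm^{1/2}$ for every unit
cube $Q\subset\R^d$.
\item If $\Phi\ge0$ and $\int_Q\Phi^{1/2}\le m^{1/2}$ for every unit cube $Q$,
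then $\E[(1+|V|)^s\Phi(V)^s]\le Cm^s$. Here $V$ is as in Theorem~\ref{thm:fluct}
and $C=C(A_0,A_1,a,d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A bounded $F$ is the Poisson integral of its boundary values, so it is
measurable in $\eta$. Average $F$ and use Fubini's theorem and dominated
convergence.

(ii) A line $v-x\one$ meets $Q$ for $x$ in an interval of length at most $1$.
Apply \eqref{eq:kolm} at height $1$ above that interval and integrate over the
lines.

(iii) By H\"older's inequality,
$\E[1_Q(V)\Phi(V)^s]\le\PP(V\in Q)^{1-2s}A_0^{2sd}m^s$. We sum over the cubes
$k+[0,1)^d$, $k\in\Z^d$. By independence it is enough to bound the sum for $d=1$.
With $p_k=\PP(V\in[k,k+1))$,
\begin{equation*}
\sum_k(1+|k|)^sp_k^{1-2s}\le\Big(\sum_k(1+|k|)^ap_k\Big)^{1-2s}
\Big(\sum_k(1+|k|)^{-\nu}\Big)^{2s},
\end{equation*}
where $\nu=(a(1-2s)-s)/(2s)\ge5/2$. Both factors are bounded.
\end{proof}

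\section{Analysis of the propagator as a function of the potentials in one
slice}\label{sec:prop}

Here we derive Theorem~\ref{thm:current} from Theorem~\ref{thm:fluct}. The two
propositions below provide the function to which that theorem is applied and an
upper bound for its fluctuations.

The Dyson series shows that the blocks of the propagator restricted to a finite
interval $\Lambda\subset\Z$ converge to those of $U$ as $\Lambda\uparrow\Z$. By
Fatou's lemma we may therefore work on a finite $\Lambda\supset[-1,L+1]$, so that
all operators are matrices. We fix the potentials outside the slices $1,\dots,L$
and let $\F_n$ be generated by $V_1,\dots,V_n$.

Let $\pi_n\psi=\psi_n$ and let $P$ be the projection onto the slices $x\le0$. For
$1\le n\le L$ let $H^{(n)}$ be $H$ with $B_{n-1}$ replaced by $0$, and let
$U^{(n)}$ be its propagator. Set
\begin{equation*}
X(u)=U(u,0)P,\qquad Y_n(u)=U^{(n)}(u,0)P,\qquad
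\phi_n=i\Tr\big(P-Y_n(t)^*X(t)\big).
\end{equation*}
The range of $Y_n(u)$ lies in the slices $x<n$, and $Y_n$ is
$\F_{n-1}$-measurable. Since $X^*X=Y_n^*Y_n=P$,
\begin{equation}\label{eq:charge}
\cN_L(t)\le\norm{X(t)-Y_n(t)}_2^2=2\Im\phi_n .
\end{equation}

\begin{proposition}\label{prop:herglotz}
Replace $V_n$ by $V_n-z$. Then $\phi_n$ is entire in $z$, and for $\Im z\ge0$
\begin{equation*}
\Im\phi_n\ge0,\qquad|\phi_n|\le Wt\min(1,1/\Im z).
\end{equation*}
\end{proposition}

\begin{proof}
Write $Y=Y_n$, $y=\Im z$ and $H_z=H-z\pi_n^*\pi_n$. The solution $X$ of
$iX'=H_zX$, $X(0)=P$, is entire in $z$, and it is a contraction for $y\ge0$. Hence
$|\Tr Y^*X|\le\Tr P$, which gives $\Im\phi_n\ge0$.

Let $w(u)=B_{n-1}(u)^*\pi_{n-1}Y(u)$. Since $\pi_nY=0$, we have
$(H_z-H^{(n)})Y=\pi_n^*w$ and $(Y^*X)'=-iw^*\pi_nX$. Thus
\begin{equation}\label{eq:duhamel}
P-Y(t)^*X(t)=i\int_0^tw(u)^*\pi_nX(u)\,du .
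\end{equation}
Both $w(u)$ and $\pi_nX(u)$ are contractions of rank at most $W$, so their
Hilbert--Schmidt norms are at most $\sqrt W$. This proves $|\phi_n|\le Wt$.

The difference $\Xi=X-Y$ solves $i\Xi'=H_z\Xi+\pi_n^*w$ with $\Xi(0)=0$, and
$\pi_n\Xi=\pi_nX$. Therefore
\begin{equation*}
0\le\norm{\Xi(t)}_2^2\le
\int_0^t\big(-2y\norm{\pi_nX}_2^2+2\norm{\pi_nX}_2\norm w_2\big)\,du .
\end{equation*}
By Cauchy--Schwarz, $\int_0^t\norm{\pi_nX}_2^2\,du\le Wt/y^2$. Inserting this in
\eqref{eq:duhamel} gives $|\phi_n|\le Wt/y$.
\end{proof}

\begin{proposition}\label{prop:bessel}
For $t\ge1$ there is $n\in\{1,\dots,L\}$ such that
\begin{equation*}
\E\big|\E(\phi_n|\F_n)-\E(\phi_n|\F_{n-1})\big|\le4WtL^{-1/3}.
\end{equation*}
\end{proposition}

\begin{proof}
The matrices $\Delta_n=\E(X(t)|\F_n)-\E(X(t)|\F_{n-1})$ are orthogonal martingale
differences, and $Y_1$ is not random. Bessel's inequality, \eqref{eq:charge} and
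Proposition~\ref{prop:herglotz} give
\begin{equation*}
\sum_{n=1}^L\E\norm{\Delta_n}_2^2\le\E\norm{X(t)-Y_1(t)}_2^2\le2Wt .
\end{equation*}
Fix $n$ with $\E\norm{\Delta_n}_2^2\le2Wt/L$, and let $Y$ and $w$ be as above.

To pass from the Hilbert--Schmidt norm to the trace we approximate
\eqref{eq:duhamel} by a matrix of low rank. Let $O(u)$ be the unitary solution of
$iO'=(S_{n-1}+V_{n-1})O$, $O(0)=I$, and put $A(u)=O(u)^*\pi_{n-1}Y(u)$. Then
$A'=-iO^*B_{n-2}^*\pi_{n-2}Y$, so $\norm{A'}_2\le\sqrt W$. Given an integer
$k\ge1$, let $\Pi$ be the orthogonal projection onto the span of the ranges of
$A(jt/k)^*$, $0\le j<k$. It is $\F_{n-1}$-measurable and has rank at most $kW$.
Since $A(jt/k)(1-\Pi)=0$ and $w=B_{n-1}^*OA$, we have
$\norm{w(u)(1-\Pi)}_2\le\sqrt W\,t/k$ on $[0,t]$. By \eqref{eq:duhamel},
\begin{equation*}
\big|\phi_n-i\Tr\Pi P+i\Tr\big((Y(t)\Pi)^*X(t)\big)\big|\le Wt^2/k .
\end{equation*}
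Also $\norm{Y(t)\Pi}_2\le\sqrt{kW}$. It follows that
\begin{equation*}
\big|\E(\phi_n|\F_n)-\E(\phi_n|\F_{n-1})\big|
\le\sqrt{kW}\,\norm{\Delta_n}_2+2Wt^2/k .
\end{equation*}
Take expectations and choose $k=\lceil tL^{1/3}\rceil\le2tL^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:current}]
(i) Take $n$ from Proposition~\ref{prop:bessel} and fix $V_1,\dots,V_{n-1}$. By
Proposition~\ref{prop:herglotz} and Lemma~\ref{lem:class}(i), $\E(\phi_n|\F_n)$ is
in $\cP(Wt)$ as a function of $V_n\in\R^W$. Apply Theorem~\ref{thm:fluct} with
$\gamma=\E(\phi_n|\F_{n-1})$ and average over $V_1,\dots,V_{n-1}$. With
\eqref{eq:charge} this gives
\begin{equation*}
\E\,\cN_L(t)\le2\E|\gamma|\le4Wt\big(M^{-1}+2e^{C_0M}L^{-1/3}\big),\qquad M\ge1 .
\end{equation*}
The choice $M=\max(1,(\log L)/(6C_0))$ proves (i).

(ii) By unitarity $\cN_1(t)\le WL+\cN_L(t)$. Take $L=\lceil\sqrt t\,\rceil$.

(iii) The function $p(y,x)=\E\norm{U(t,0)(y,x)}_2^2$ satisfies $p(y+q,x+q)=p(y,x)$.
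Hence
\begin{equation*}
\sum_{x=0}^{q-1}\sum_{y>x}(y-x)p(y,x)=\sum_{j=0}^{q-1}\ \sum_{x\le j<y}p(y,x).
\end{equation*}
Our hypotheses are invariant under translations and reflections of $\Z$. So (ii)
bounds each of the $q$ inner sums on the right, and the terms with $y<x$ are
treated in the same way.
\end{proof}

\section{Fluctuations imply decay on the scale
\texorpdfstring{$\exp(CT)$}{exp(CT)}}\label{sec:periodic}

Throughout this section the drive has period $T\ge1$, and $s=a/8$. The main step
towards Theorem~\ref{thm:periodic} is Proposition~\ref{prop:initial}, where
Theorem~\ref{thm:fluct} is applied to a reflection coefficient. Absorbing contacts
and the analytic dependence of scattering data on the potentials are also central
to the recent work \cite{OAI} on the static model in the plane. The remaining
steps adapt known techniques. These are fractional moments \cite{AM}, with
Hilbert--Schmidt smoothing as in \cite{AENSS}, and the passage from one energy to
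all energies as in \cite{vDK,ETV}.

Let $\h=L^2(\R/T\Z,dt/T;\CC^W)$, with inner product linear in the second argument.
For a finite $\Lambda\subset\Z$ the quasi-energy operator \cite{How} is
$K_\Lambda=-i\partial_t+H_\Lambda(t)$ on $\h^\Lambda$. It is a block Jacobi
operator with diagonal blocks $D_n+V_n$, where $D_n=-i\partial_t+S_n(t)$. Let
$e_j$ be an orthonormal eigenbasis of $U_\Lambda(T,0)$, with eigenvalues
$e^{-iE_jT}$, $E_j\in[0,2\pi/T)$. The Floquet modes
$\varphi_j(t)=e^{iE_jt}U_\Lambda(t,0)e_j$ are periodic. The functions
$e^{2\pi ilt/T}\varphi_j$, $l\in\Z$, form an orthonormal eigenbasis of $K_\Lambda$.
So the spectrum of $K_\Lambda$ consists of $W|\Lambda|$ arithmetic progressions of
step $2\pi/T$. For one slice this gives
\begin{equation}\label{eq:HS}
\norm{(D_n+v-E-i)^{-1}}_2^2\le W(1+T/2)\le2WT
\end{equation}
for every real diagonal $v$ and every $E\in\R$.

We fix $E\in\R$ and write $G_\Lambda=(K_\Lambda-E)^{-1}$. Its blocks
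$G_\Lambda(x,y)$ act on $\h$. All estimates are uniform in $E$.

\begin{lemma}\label{lem:wegner}
For $\delta>0$ we have $\PP(\norm{G_\Lambda}\ge1/\delta)\le CT|\Lambda|\delta^{a/2}$.
Consequently $\E\norm{G_\Lambda}^{s/2}\le CT|\Lambda|$.
\end{lemma}

\begin{proof}
We may assume $\delta\le1$. Let $R=\delta^{-1/2}$. Outside an event of probability
$C|\Lambda|\delta^{a/2}$ all potentials in $\Lambda$ are bounded by $R$. Suppose
that they are, and that $K_\Lambda$ has a unit eigenvector $\varphi$ with
eigenvalue within $\delta$ of $E$. With $D=\bigoplus D_n$ we get
$\norm{(D-E)\varphi}\le4R$. The spectral subspace $\{|D-E|\le8R\}$ has a non-random
orthonormal basis of at most $CRT|\Lambda|$ vectors $g_k$, each supported on one
slice. Then
\begin{equation*}
\tfrac34\le\sum_k|\ip{g_k}\varphi|^2
\le2\delta\sum_k\Im\ip{g_k}{(K_\Lambda-E-i\delta)^{-1}g_k}.
\end{equation*}
If $g$ is supported on one site, then $\ip g{(K_\Lambda-E-i\delta)^{-1}g}$ is in
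$\cP(\norm g^2)$ as a function of the potential there, by Lemma~\ref{lem:diss}. By
\eqref{eq:mass} its imaginary part has mean at most $\pi A_0\norm g^2$. The
imaginary part is a non-negative quadratic form in $g$, so each term of the last
sum has mean at most $\pi A_0W$. Markov's inequality bounds the probability of the
display by $C\delta RT|\Lambda|$. The moment bound follows by integration.
\end{proof}

We now set up the scattering problem. Fix a bounded self-adjoint operator $\Sigma$
on $\h$ and a unit vector $f\in\h$, regarded as supported on slice $1$. Let $K_N$
be $K_{[1,N]}$ with $D_1$ replaced by $D_1-\Sigma$. Put
\begin{equation*}
G_N=(K_N-E)^{-1},\qquad\widehat G_N=(K_N-E-i\ip f\cdot f)^{-1},\qquad
\mu_N=\ip f{G_Nf}\in\R .
\end{equation*}
No constant below depends on $\Sigma$ or $f$.

These inverses exist almost surely. Indeed, the restriction of $K_N$ to any set of
slices has discrete spectrum, which is translated when all potentials are shifted
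together. So almost surely $E$ is an eigenvalue of none of these restrictions. By
Lemma~\ref{lem:diss}, the inverses then also exist when the potentials on some
slices are given negative imaginary parts. The rank one formula gives
\begin{equation}\label{eq:rankone}
\widehat G_Nf=\frac{G_Nf}{1-i\mu_N},\qquad
\widehat G_N^*f=\frac{G_Nf}{1+i\mu_N}.
\end{equation}

\begin{lemma}\label{lem:apriori}
We have $\E|\mu_N|^s\le C$. Moreover, let $N\ge3$, $y\in[1,N]$, $J=\{y,N-1,N\}$,
and let $\E_J$ be the expectation over the potentials $V_J$ in these slices. For
almost all values of the other potentials and all $h\in\h$,
\begin{equation*}
\E_J\big[(1+|V_J|)^s\norm{\widehat G_N(N,y)h}^s\big]\le CT^{s/2}\norm h^s .
\end{equation*}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:diss}, $\mu_N$ is in $\cP(1)$ as a function of $V_1$. The first
claim follows from Lemma~\ref{lem:class}(ii),(iii).

In the same way $\ip g{\widehat G_Ng}$ is in $\cP(\norm g^2)$ as a function of
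$V_J$, if $g$ is supported on $J$. By Lemma~\ref{lem:class}(ii) and polarization,
for every unit cube $Q$, $x\in J$ and $g\in\h$,
\begin{equation*}
\int_Q|\ip g{\widehat G_N(x,y)h}|^{1/2}\,dV_J\le C(\norm g\norm h)^{1/2}.
\end{equation*}
Let $A$ be a Hilbert--Schmidt operator on $\h$. Take $g=\sum_k\xi_kA^*h_k$, with
$h_k$ an orthonormal basis and $\xi_k$ independent standard complex Gaussians.
Then $\E_\xi\norm g^2=\norm A_2^2$, and $\ip g\psi$ is Gaussian with variance
$\norm{A\psi}^2$. Averaging over $\xi$ gives
\begin{equation}\label{eq:smooth}
\int_Q\norm{A\widehat G_N(x,y)h}^{1/2}\,dV_J\le C(\norm A_2\norm h)^{1/2}.
\end{equation}

Let $v$ be the value of $V_N$ at the center of $Q$, let $R=(D_N+v-E-i)^{-1}$, and
let $\psi_x=\widehat G_N(x,y)h$. The equation on the last slice reads
\begin{equation*}
\psi_N=R\big(\delta_{yN}h-B_{N-1}^*\psi_{N-1}-(V_N-v+i)\psi_N\big).
\end{equation*}
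On $Q$ the matrix $V_N-v+i$ is a combination of the $W$ coordinate projections with
coefficients of modulus at most $2$. So \eqref{eq:HS} and \eqref{eq:smooth} give
$\int_Q\norm{\psi_N}^{1/2}\le CT^{1/4}\norm h^{1/2}$. Now apply
Lemma~\ref{lem:class}(iii).
\end{proof}

\begin{proposition}\label{prop:initial}
There is an integer $N_0\le e^{CT}$, depending only on $T,A_0,A_1,a,W$, such that
\begin{equation*}
\E\norm{G_{N_0}(N_0,1)f}^{s/2}\le e^{-1}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\beta_N=\E\norm{\widehat G_N(N,1)f}^s$. We will show that
\begin{equation}\label{eq:beta}
\beta_N\le e^{CT}N^{-s/4},\qquad N\ge3 .
\end{equation}
This suffices, since \eqref{eq:rankone}, Cauchy--Schwarz and
Lemma~\ref{lem:apriori} give $\E\norm{G_N(N,1)f}^{s/2}\le C\beta_N^{1/2}$. For
$N<10$, \eqref{eq:beta} follows from Lemma~\ref{lem:apriori}. Let $N\ge10$.

Let $\widetilde G$ be $\widehat G_N$ with $V_{N-1}$ and $V_N$ replaced by $-i$, and
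let $\chi$ be the restriction of $\widetilde Gf$ to these two slices. By the
resolvent identity,
\begin{equation*}
\widehat G_N(N,1)f=\chi_N-\sum_{y=N-1}^N\widehat G_N(N,y)(V_y+i)\chi_y .
\end{equation*}
The vector $\chi$ does not depend on $V_{N-1}$ or $V_N$. Splitting each $\chi_y$
into its $W$ components and using Lemma~\ref{lem:apriori}, we get
\begin{equation}\label{eq:close}
\beta_N\le CT^{s/2}\,\E\norm\chi^s .
\end{equation}

Define the reflection coefficient $r=1+2i\ip f{\widetilde Gf}$. By \eqref{eq:ward},
$\Im\ip f{\widetilde Gf}=|\ip f{\widetilde Gf}|^2+\norm\chi^2$, that is,
\begin{equation}\label{eq:flux}
1-|r|^2=4\norm\chi^2 .
\end{equation}
Let $\F_n$ be generated by $V_1,\dots,V_n$, and let
$\Delta_n=\E(r|\F_n)-\E(r|\F_{n-1})$. Bessel's inequality gives
$\sum_n\E|\Delta_n|^2\le1$. So we can fix $n$ with $N/2+1\le n\le N-2$ and
$\E|\Delta_n|^2\le4/N$.

Put
\begin{equation*}
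w=B_{n-1}^*\widehat G_{n-1}(n-1,1)f,\qquad
r_0=\frac{1+i\mu_{n-1}}{1-i\mu_{n-1}},\qquad
\phi=\ip w{\widetilde G(n,n)w}.
\end{equation*}
Here $w$ and $r_0$ are $\F_{n-1}$-measurable and $|r_0|=1$. By \eqref{eq:rankone},
$r_0=1+2i\ip f{\widehat G_{n-1}f}$ and
$\widehat G_{n-1}^*f=\bar r_0\widehat G_{n-1}f$. Splitting $[1,N]$ between $n-1$
and $n$ and using \eqref{eq:schur}, we find
\begin{equation*}
r=r_0(1+2i\phi).
\end{equation*}
This identity and the bound $|r|\le1$ persist when $V_n$ is replaced by $V_n-z$
with $\Im z>0$, so $|\phi|\le1$ there. By Lemmas~\ref{lem:diss}
and~\ref{lem:class}(i), $\E(\phi|\F_n)$ is in $\cP(\norm w^2)$ as a function of
$V_n$.

Let $\gamma=\E(\phi|\F_{n-1})$. By \eqref{eq:flux} and Jensen's inequality,
\begin{equation*}
4\E(\norm\chi^2|\F_{n-1})\le1-|1+2i\gamma|^2\le4|\gamma| .
\end{equation*}
Theorem~\ref{thm:fluct} now gives, for any $M\ge1$,
\begin{equation*}
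\E(\norm\chi^2|\F_{n-1})\le\frac{2\norm w^2}M
+e^{C_0M}\,\E\big(|\Delta_n|\,\big|\,\F_{n-1}\big).
\end{equation*}
Raise this to the power $s/2$, take expectations, and use Jensen's inequality and
\eqref{eq:close}. The result is
\begin{equation*}
\beta_N\le C(T/M)^{s/2}\beta_{n-1}+CT^{s/2}e^{C_0M}N^{-s/4}.
\end{equation*}
Choose $M=C'T$ so that the first coefficient is at most $1/4$. Since $n-1\ge N/2$,
\begin{equation*}
N^{s/4}\beta_N\le\tfrac12(n-1)^{s/4}\beta_{n-1}+e^{CT},
\end{equation*}
and \eqref{eq:beta} follows by induction on $N$.
\end{proof}

\begin{proposition}\label{prop:decay}
For all $x\in\Z$ and $k\ge1$,
\begin{equation*}
\E\norm{G_{[x,x+kN_0]}(x+kN_0,x)}^{s/2}\le CT^2e^{-k}.
\end{equation*}
\end{proposition}

\begin{proof}
We may take $x=0$. Let $Z_k=G_{[0,kN_0]}(kN_0,0)$ and $l=kN_0$. By
\eqref{eq:schur},
\begin{equation*}
Z_{k+1}=-G'(l+N_0,l+1)B_l^*Z_k ,
\end{equation*}
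where $G'$ is the Green's function of $[l+1,l+N_0]$ with the boundary term
$\Sigma=B_l^*G_{[0,l]}(l,l)B_l$. We condition on $V_0,\dots,V_l$, apply
Proposition~\ref{prop:initial}, and iterate. For every $h\in\h$ this gives
\begin{equation*}
\E\big(\norm{Z_kh}^{s/2}\,\big|\,V_0\big)\le e^{-k}\norm{Z_0h}^{s/2}.
\end{equation*}
Let $h$ be a standard Gaussian vector in the range of a finite rank projection
$\Pi$. Then $\norm{Z_k\Pi}^{s/2}\le C\E_h\norm{Z_kh}^{s/2}$ and
$\E_h\norm{Z_0h}^{s/2}\le\norm{Z_0}_2^{s/2}$. Letting $\Pi\uparrow I$ we obtain
$\E\norm{Z_k}^{s/2}\le Ce^{-k}\E\norm{Z_0}_2^{s/2}$. By \eqref{eq:HS} and the
resolvent identity, $\norm{Z_0}_2\le\sqrt{2WT}(1+\norm{Z_0})$.
Lemma~\ref{lem:wegner} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Let $k\ge1$, $L=kN_0+1$ and $\epsilon=e^{-k/10}$. Write $\Lambda_x=[x-L,x+L]$ and
\begin{equation*}
g_x(E)=\norm{G_{\Lambda_x}(x,x-L)}+\norm{G_{\Lambda_x}(x,x+L)} .
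\end{equation*}
By the resolvent identity,
$G_{\Lambda_x}(x,x+L)=-G_{\Lambda_x}(x,x)B_xG_{[x+1,x+L]}(x+1,x+L)$, and similarly
at $x-L$. Green's functions at real energy are self-adjoint, so
Proposition~\ref{prop:decay} applies at both ends. With Lemma~\ref{lem:wegner} and
Cauchy--Schwarz it gives $\E g_x(E)^{s/4}\le CT^2L\epsilon^5$.

Suppose that $g_x(E_0)>2\epsilon$ for some $E_0\in[0,2\pi]$ at distance at least
$\epsilon$ from the spectrum of $K_{\Lambda_x}$. For $|E-E_0|\le\epsilon/2$ the
function $g_x$ is Lipschitz with constant $8\epsilon^{-2}$. So $g_x>\epsilon$ for
$|E-E_0|\le\epsilon^3/8$, and $\int_{-1}^{2\pi+1}g_x^{s/4}\,dE\ge\epsilon^4/4$. By
Markov's inequality this has probability at most $CT^2L\epsilon$.

Now let $|x-y|>2L$, so that $K_{\Lambda_x}$ and $K_{\Lambda_y}$ are independent.
The first has at most $CTL$ eigenvalues in $[-1,2\pi+1]$. By
Lemma~\ref{lem:wegner}, the probability that one of them is within $2\epsilon$ of
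the spectrum of the second is at most $C(TL)^2\epsilon^{a/2}$. Hence, outside an
event of probability $C(TL)^2\epsilon^{a/2}$, every $E\in[0,2\pi]$ satisfies
$g_x(E)\le2\epsilon$ or $g_y(E)\le2\epsilon$.

Let $\Lambda$ be a finite interval containing $\Lambda_x$, $\Lambda_y$ and their
neighbors, and let $\varphi_j$ be its Floquet modes. Put
\begin{equation*}
\alpha_j(n)=\norm{(\varphi_j)_n}_{\h},\qquad
\mathcal Q(x,y)=\sum_j\alpha_j(x)\alpha_j(y).
\end{equation*}
For each $t$ the vectors $\varphi_j(t)$ form an orthonormal basis. Hence
$\sum_j\alpha_j(n)^2=W$ and $\mathcal Q\le W$. If $g_x(E_j)\le2\epsilon$, the
eigenvalue equation gives
\begin{equation*}
\alpha_j(x)\le2\epsilon\big(\alpha_j(x-L-1)+\alpha_j(x+L+1)\big),
\end{equation*}
and likewise for $y$. By Cauchy--Schwarz, $\mathcal Q(x,y)\le8W\epsilon$ outside
the exceptional event. We take the largest $k$ allowed by $|x-y|>2L$, or use
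$\mathcal Q\le W$ if there is none. For all $x,y$ and all large $\Lambda$ we get
\begin{equation}\label{eq:correlator}
\E\mathcal Q(x,y)\le e^{CT}\exp(-c|x-y|/N_0).
\end{equation}

We have $U_\Lambda(t,t')=\sum_je^{-iE_j(t-t')}\varphi_j(t)\varphi_j(t')^*$. Since
$S_n+V_n$ is Hermitian, the derivative of $|\varphi_j(t)_n|$ is bounded in modulus
by $|\varphi_j(t)_{n-1}|+|\varphi_j(t)_{n+1}|$. Hence
$\sup_t|\varphi_j(t)_n|\le T\sum_{|n'-n|\le1}\alpha_j(n')$, and
\begin{equation*}
\sup_{t,t'}\norm{U_\Lambda(t,t')(x,y)}
\le T^2\sum_{|x'-x|\le1,\ |y'-y|\le1}\mathcal Q(x',y').
\end{equation*}
Let $\Lambda\uparrow\Z$. By Fatou's lemma the expectation in the theorem obeys the
bound \eqref{eq:correlator}, with a larger $C$. It is also at most $1$, so we may
raise that bound to the power $(\log2)/(CT)$. This gives the stated form. Summing
over the pairs of slices in $\cN_1$ gives the last claim.
\end{proof}

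\section{Drives that attain the bounds}\label{sec:examples}

In this section $W=1$ and constants depend only on $b$. The drives in
Theorem~\ref{thm:sharp} exchange neighboring sites, alternately on the even and on
the odd bonds, as in a Thouless pump. We need a pulse which performs the exchange
with exponentially small error for all potentials at once. We use a frequency
sweep of the kind familiar from adiabatic passage in optics \cite{AE}, and compute
its error from a monodromy.

\begin{lemma}\label{lem:pulse}
Let $J_\tau(t)=(\sin(t/\tau))^{-2i\tau}$ for $0<t<\pi\tau$. There are $c_1>0$ and
$\tau_0\ge1$ such that for $\tau\ge\tau_0$ and $|v_1|,|v_2|\le b$ the propagator of
\begin{equation*}
\begin{bmatrix}v_1&J_\tau(t)\\ \overline{J_\tau(t)}&v_2\end{bmatrix}
\end{equation*}
over $[0,\pi\tau]$ has diagonal entries of modulus at most $e^{-c_1\tau}$.
\end{lemma}

\begin{proof}
Subtracting a multiple of the identity, we may assume $v_1=-v_2=\delta$ with
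$|\delta|\le b$. The propagator $\mathcal U$ is then in $SU(2)$, with diagonal
entries $\alpha$ and $\bar\alpha$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli
matrices, and put $x=t/\tau-\pi/2$ and $g(x)=(\cos x)^{i\tau\sigma_3}$.
Multiplication by $g$ turns solutions of our equation into solutions of
\begin{equation}\label{eq:ode}
i\psi'(x)=\tau\big(\sigma_1+(\delta+\tan x)\sigma_3\big)\psi(x).
\end{equation}

The coefficients of \eqref{eq:ode} are $\pi$-periodic and analytic in the upper
half-plane. The points $\pm\pi/2$ are singularities of the first kind with residue
matrix $i\tau\sigma_3$, whose eigenvalues do not differ by an integer. Hence
\cite[Chapter~4, Theorem~4.1]{CL} there are fundamental matrices
\begin{equation*}
\Psi_\pm(x)=\Phi(\zeta)\zeta^{i\tau\sigma_3},\qquad\zeta=x\mp\pi/2,\quad
0\le\arg\zeta\le\pi,
\end{equation*}
with $\Phi$ analytic near $0$ and $\Phi(0)=I$. They continue to the upper
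half-plane and to $(-\pi/2,\pi/2)$, and $\Psi_+(x+\pi)=\Psi_-(x)$.

As $x\downarrow-\pi/2$ we have $g^{-1}\Psi_-\to I$. As $x\uparrow\pi/2$ we
therefore have $g^{-1}\Psi_-\to\mathcal U$, while
$g^{-1}\Psi_+\to e^{-\pi\tau\sigma_3}$. Thus
$\Psi_-=\Psi_+e^{\pi\tau\sigma_3}\mathcal U$, and
\begin{equation*}
\Psi_-(x+\pi)=\Psi_-(x)\,e^{\pi\tau\sigma_3}\mathcal U .
\end{equation*}
So the transfer matrix of \eqref{eq:ode} from $iy$ to $iy+\pi$ is conjugate to
$e^{\pi\tau\sigma_3}\mathcal U$ for every $y>0$. As $y\to\infty$, $\tan x\to i$
uniformly on this segment. Taking traces,
\begin{equation*}
\alpha e^{\pi\tau}+\bar\alpha e^{-\pi\tau}=2\cos(\pi\tau\lambda),\qquad
\lambda^2=1+(\delta+i)^2 .
\end{equation*}
Hence $|\alpha|\le\cosh(\pi\tau\Im\lambda)/\sinh(\pi\tau)$. Finally,
$(\Im\lambda)^2=\frac12(|\delta|\sqrt{\delta^2+4}-\delta^2)$ is continuous and less
than $1$, so its maximum over $|\delta|\le b$ is less than $1$.
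\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Given $\tau_j\ge\tau_0$, let $t_k=\pi(\tau_1+\dots+\tau_k)$ and $t_0=0$. Take
$S_n=0$. On $[t_{j-1},t_j]$ set $B_n(t)=J_{\tau_j}(t-t_{j-1})$ if $n\equiv j-1$
modulo $2$, and $B_n=0$ otherwise. The propagator of this stage is a direct sum of
$2\times2$ unitaries. By Lemma~\ref{lem:pulse} each is within $2e^{-c_1\tau_j}$ of
an exact exchange, meaning a unitary with zero diagonal.

For even $x$, $k$ stages of exact exchanges carry $\delta_x$ to a unimodular
multiple of $\delta_{x+k}$. Suppose that the errors on the $k$ bonds crossed on the
way add up to at most $1/2$. Then a telescoping sum gives
\begin{equation}\label{eq:moved}
|U(t_k,0)(x+k,x)|\ge1/2 .
\end{equation}
During the next stage the pair $\{x+k,x+k+1\}$ is isolated. So it carries
probability at least $1/4$ for all $t\in[t_k,t_{k+1}]$.

(iii) Take $\tau_j=T/(2\pi)$. The drive is $T$-periodic, and \eqref{eq:moved} holds
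for $4k\le e^{c_1T/(2\pi)}$.

(ii) Take $\tau_j=C\log(j+1)$, with $C$ so large that $\tau_1\ge\tau_0$ and
$\sum_j2e^{-c_1\tau_j}\le1/2$. Then \eqref{eq:moved} holds for all $k$ and all even
$x$. For $t\in[t_k,t_{k+1}]$ both quantities in (ii) are at least $k/8$, and
$k\ge ct/\log t$ when $t$ is large.

(i) Take $\tau_j=\tau=C\log L\ge\tau_0$, with $2(L+1)e^{-c_1\tau}\le1/2$. On the
bonds $(n,n+1)$ with $n\notin[0,L]$ replace $J_\tau$ by the constant $1/(2\tau)$.
The potentials vanish at both ends of these bonds, so the exchange there is exact.
Thus \eqref{eq:moved} holds for all $k$ and all even $x$. It follows that
$\cN_L(t)\ge(k-L)/8$ on $[t_k,t_{k+1}]$, where $t_k=\pi\tau k$.
\end{proof}

\begin{remark}
Suppose that the potentials take finitely many values, and let
$\delta_1,\dots,\delta_l$ be the distinct values of $(V_n-V_{n+1})/2$. Consider
piecewise constant pulses with values in $\{0,1,i\}$, acting on $SU(2)^l$. The Lie
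algebra they generate contains $(i\delta_j\sigma_3)_j$, $(i\sigma_1)_j$ and
$(i\sigma_2)_j$. By taking brackets it contains $(ip(\delta_j)\sigma_1)_j$ and
$(ip(\delta_j)\sigma_2)_j$ for every real polynomial $p$, so it is all of
$\mathfrak{su}(2)^l$. If $X_1,\dots,X_r$ generate the Lie algebra of a compact
connected Lie group, then every element of the group is a finite product of factors
$e^{tX_i}$ with $t\ge0$ \cite{JS}. Hence some pulse is an exact exchange for all
$\delta_j$ at once. The resulting periodic drive has $\cN_1(t)$ growing linearly,
so Theorems~\ref{thm:current} and~\ref{thm:periodic} fail for such laws.
\end{remark}

\appendix

\section{The inequalities of Jensen and Kolmogorov}\label{app:herglotz}

We recall three classical facts; see \cite[Chapters~2--4]{Dur}. For $\Im z>0$ let
$d\omega_z(x)=\pi^{-1}\Im z\,|x-z|^{-2}\,dx$.

\begin{lemma}
Let $F$ be analytic in the upper half-plane with $\Im F\ge0$. Then $F(x+i0)$ exists
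for almost every $x$, and for every $\gamma\in\CC$
\begin{align}
\int|F(x+i0)|^{1/2}\,d\omega_z(x)&\le\sqrt2\,|F(z)|^{1/2},\label{eq:kolm}\\
\log|F(z)-\gamma|&\le\int\log|F(x+i0)-\gamma|\,d\omega_z(x).\label{eq:jensen}
\end{align}
If in addition $|F(z)|\le m/\Im z$, then
\begin{equation}\label{eq:mass}
\int\Im F(x+i0)\,dx\le\pi m .
\end{equation}
\end{lemma}

\begin{proof}
A non-negative harmonic function dominates the Poisson integral of its boundary
values. Applied to $\Re(-iF)^{1/2}\ge|F|^{1/2}/\sqrt2$, this gives
\eqref{eq:kolm}. Applied to $\Im F$ at $iM$, with $M\to\infty$, it gives
\eqref{eq:mass}. Since $|F|^{1/2}$ has a harmonic majorant, $F-\gamma$ transplanted
to the disk lies in $H^{1/2}$. Then \eqref{eq:jensen} is Jensen's inequality for
that class.
\end{proof}

\section{Dissipative resolvents}

\begin{lemma}\label{lem:diss}
Let $K$ be self-adjoint with compact resolvent, and let $\Gamma\ge0$ be bounded. If
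$\ker K\cap\ker\Gamma=\{0\}$, then $K-i\Gamma$ is invertible, and
$\psi=(K-i\Gamma)^{-1}g$ satisfies
\begin{equation}\label{eq:ward}
\Im\ip g\psi=\ip\psi{\Gamma\psi}.
\end{equation}
If moreover $\Gamma\ge y\Pi$, where $y>0$ and $\Pi$ is an orthogonal projection
with $\Pi g=g$, then $|\ip g\psi|\le\norm g^2/y$.
\end{lemma}

\begin{proof}
For any solution of $(K-i\Gamma)\psi=g$, pairing with $\psi$ gives
\eqref{eq:ward}. With $g=0$ this shows that the kernel is
$\ker K\cap\ker\Gamma$. An injective operator with compact resolvent is invertible.
Finally, $y\norm{\Pi\psi}^2\le|\ip g\psi|\le\norm g\norm{\Pi\psi}$.
\end{proof}

We also use two standard identities for Schur complements. Let
\begin{equation*}
\begin{bmatrix}A&B\\B^*&D\end{bmatrix}^{-1}
=\begin{bmatrix}G_{11}&G_{12}\\G_{21}&G_{22}\end{bmatrix},
\end{equation*}
with $B$ bounded and $A$ invertible. Then $G_{22}=(D-B^*A^{-1}B)^{-1}$, and
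\begin{equation}\label{eq:schur}
G_{21}=-G_{22}B^*A^{-1},\qquad G_{11}=A^{-1}+A^{-1}BG_{22}B^*A^{-1}.
\end{equation}

\end{document}
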